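\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand\bC{{\mathbb C}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cD{{\mathcal D}}
\newcommand\cF{{\mathcal F}}
\newcommand\cK{{\mathcal K}}
\newcommand\cO{{\mathcal O}}
\newcommand\eps{\varepsilon}
\newcommand\ol{\overline}
\newcommand\ip[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\title{Residual finite-dimensionality and lifting results for\\ free unitary, orthogonal and symmetric groups}
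\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $N$ the full $C^*$-algebras of the quantum groups $U^+_N$, $O^+_N$ and $S^+_N$ are residually finite-dimensional and have the lifting property. Both facts follow from one lifting theorem: a representation in a quotient of a $C^*$-algebra $B$ can be approximated by images of corners of representations in matrix algebras over $B$. Outside of a few small cases the size of the matrices depends only on $N$. In particular, matrices that almost satisfy the defining relations are then close to corners of exact solutions whose dimension is larger by a bounded factor.
\end{abstract}

\section*{Introduction}

A principal use of topological generation for compact quantum groups has been to produce finite-dimensional representations. For the free unitary, orthogonal and symmetric groups the outcome is the following result, due to Chirvasitu \cite{chi-rfd,chi-tg} for the first two families and to Brannan, Chirvasitu and Freslon \cite{bcf} for the third.

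\begin{theorem}\label{th.old}
If $G$ is $U^+_N$, $O^+_N$ or $S^+_N$, then the finite-dimensional $*$-representations of the Hopf $*$-algebra $\cO(G)$ separate its points.
\end{theorem}

In other words, the discrete duals are {\it residually finite}. This implies hyperlinearity and the factorization property \cite{bbcw,bw,bcv}, and it has been extended to tracial quantum automorphism groups in \cite{behy}.

Theorem \ref{th.old} does not say whether the finite-dimensional representations approximate {\it all} Hilbert space representations. That is a question about the universal $C^*$-completion $C(G)$ of $\cO(G)$, the analogue of a full group $C^*$-algebra. Full $C^*$-algebras of countable free groups are residually finite-dimensional (RFD) by a theorem of Choi \cite{choi}, and have the lifting property (LP) by a theorem of Kirchberg \cite{kir94}. Neither property follows from residual finiteness: both fail for $SL_3(\bZ)$ \cite{bek,isw} and for $F_2\times F_2$ \cite{ioa,mip,kir93,roy}.

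We prove the analogues of Choi's and Kirchberg's theorems for all three families. To our knowledge neither was available beyond $O_2^+$ and $S^+_N$, $N\le 4$, whose algebras are of type I, and $U_2^+$, which can be reduced to a free product of type I algebras. The main statement uses the following notion. All $C^*$-algebras (other than ideals) and morphisms are unital, and $u_{ij}$ are the standard generators of $C(G)$.

\begin{definition}\label{def.lift}
Let $q:B\to \ol B$ be a surjective morphism of $C^*$-algebras. An {\it $(n,\eps)$-lift} of a morphism $\pi:C(G)\to \ol B$ is a morphism $\rho:C(G)\to M_n(B)$ whose upper left entry satisfies
\[
\|q(\rho(u_{ij})_{11})-\pi(u_{ij})\|\le\eps\quad\text{for all }i,j.
\]
\end{definition}

\begin{theorem}\label{th.main}
Let $G$ be $U_N^+$, $O_N^+$ or $S_N^+$, $N\ge 2$. For every $\eps>0$ there is an $n$ such that $(n,\eps)$-lifts exist for all $q$ and $\pi$. For $U_N^+$ and $O_N^+$ with $N\ge 3$, and for $S^+_N$ with $N\ge 5$, one $n$ works for all $\eps$.
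\end{theorem}

The consequences, for all such $G$, are as follows.
\begin{itemize}
\item $C(G)$ is RFD (Corollary \ref{cor.rfd}). This contains Theorem \ref{th.old}, which is not used in the proof.
\item $C(G)$ has the LP, and so its maximal and minimal tensor products with $B(\ell^2)$ agree (Corollary \ref{cor.lp}).
\item The defining relations are stable up to dilation, in both the operator norm and the normalized Hilbert--Schmidt norm, with a linear bound on the dimension (Corollary \ref{cor.stab}).
\end{itemize}

For a free group one lifts each generator to a contraction and dilates it to a unitary. The corresponding step for $S^+_N$ is impossible: by De las Cuevas, Drescher and Netzer \cite{ddn}, a matrix of positive operators with row and column sums $1$ need not dilate to a magic unitary. Nor can the form of the presentation be enough, since Fritz \cite{fri} showed that some algebras presented by finitely many overlapping partitions of unity are not RFD.

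Our approach is to add a magic unitary to its transpose and split the sum into the two eigenspaces of the flip. It turns out that the row sums only have to be correct on one eigenspace. On the other, the symmetry allows any deficit to be absorbed by the diagonal entries. What remains is a positive completion problem whose strictly positive solutions survive perturbation. We construct an explicit path of such solutions, running from a liftable one towards the given magic unitary, and cut off along the path. The other two families are then reduced to $S^+_{N^2}$.

Some ingredients are borrowed. Closing up a finite piece by a mirror image is in the spirit of Scott's reflection argument for surface groups \cite{sco}, and completions of partial magic unitaries were studied by Banica and Skalski \cite{bs}. Substituting a quasicentral approximate unit for a homotopy parameter is a technique from \cite{kir93,ls,shu,voi}. Enders and Shulman \cite{es} characterize the LP through liftings of morphisms. The passage between $O_N^+$ and $S^+_{N^2}$ by means of Weyl matrices comes from \cite{bbc,behy}.

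Section \ref{se.prel} fixes notation. Section \ref{se.main} proves Theorem \ref{th.main} for $S^+_N$. Section \ref{se.appl} treats $O_N^+$ and $U^+_N$ and derives the corollaries.

\section{Preliminaries}\label{se.prel}

We use \cite{bo} for background on $C^*$-algebras. Of the quantum groups, which were introduced in \cite{vdw,wan}, we need only the presentations.

\begin{definition}
$C(U_N^+)$ is the universal $C^*$-algebra generated by the entries of an $N\times N$ matrix $u=(u_{ij})$ such that $u$ and $\ol u=(u_{ij}^*)$ are unitary. For $C(O^+_N)$ one also requires $u_{ij}=u_{ij}^*$. For $C(S_N^+)$ one requires $u$ to be a {\it magic unitary}, that is, a matrix of projections with all row and column sums equal to $1$. Each of these algebras has a character $u_{ij}\mapsto\delta_{ij}$, the {\it counit}.
\end{definition}

\begin{definition}
A $C^*$-algebra is {\it RFD} if its finite-dimensional representations separate its points. It has the {\it LP} if every unital completely positive (ucp) map from it into a quotient $\ol B$ of a $C^*$-algebra $B$ lifts to a ucp map into $B$.
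\end{definition}

Besides the theorems of Choi and Kirchberg for $C^*(F_\infty)$, we use two facts due to Arveson \cite{arv}. Every ideal of a separable $C^*$-algebra has a sequential quasicentral approximate unit. The liftable ucp maps from a separable $C^*$-algebra into $\ol B$ form a point-norm closed set.

Our Hilbert $B$-modules are orthogonal summands of some $B^n$, and operators on them are matrices over $B$. Inner products are linear in the second variable. Constants implicit in $O(\cdot)$ depend only on $N$.

\begin{lemma}\label{le.norm}
Let $q$ and $\pi$ be as in Definition \ref{def.lift}, and let $0<\eps\le\frac12$.
\begin{enumerate}[(1)]
\item Suppose that $\rho$ is a representation of $C(G)$ on a summand of $B^n$, and that $v$ is a vector there with $\|q\ip{v}{\rho(x)v}-\pi(x)\|\le\eps$ for $x=1$ and $x=u_{ij}$. Then $\pi$ has an $(n+2,O(\eps))$-lift.
\item If $\rho$ is an $(n,\eps)$-lift and $e_1$ is the first basis vector, then
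\[
q(\rho(x))e_1=e_1\pi(x)+O(\sqrt\eps)\quad\text{for }x=u_{ij},\ u_{ij}^*.
\]
Hence $q(\rho(x)_{11})\to\pi(x)$ for every $x\in C(G)$, along any sequence of lifts with $\eps\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Replace $v$ by $v\max(1,\ip vv)^{-1/2}$. Extend $\rho$ to $B^2\oplus B^n$ by the counit, and give $v$ the two new coordinates $0$ and $(1-\ip vv)^{1/2}$. This changes the elements $q\ip{v}{\rho(x)v}$ by $O(\eps)$. Now $v$ and $e_1$ are orthonormal, and we conjugate by the unitary exchanging them.

(2) The matrices $q(\rho(u))$ and $\pi(u)$ are unitary, and the second is within $O(\eps)$ of a compression of the first. Expanding the square of the difference gives the estimate for $u_{ij}$. The same argument applies to $u^*$.
\end{proof}

For a finite set $\Omega$, a {\it $p$-cochain} is an alternating function on $\Omega^{p+1}$, with scalar or vector values. In norms and inner products each subset of $\Omega$ is counted once. We write $d$ for the simplicial coboundary, so that
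\[
(dg)_{ij}=g_j-g_i,\qquad (d\zeta)_{ijk}=\zeta_{ij}+\zeta_{jk}+\zeta_{ki},\qquad (d^*\phi)_{i\dots j}=\sum_k\phi_{ki\dots j}.
\]
In positive degrees
\begin{equation}\label{eq.hodge}
dd^*+d^*d=|\Omega|,
\end{equation}
and $\|d\|^2\le|\Omega|$ in all degrees. A {\it circulation} is a $1$-cochain annihilated by $d^*$. The circulations form the orthogonal complement of the {\it gradients} $dg$, and the scalar ones are spanned by oriented triangles.

\section{Free symmetric groups}\label{se.main}

The bulk of the paper is the proof of the following statement.

\begin{theorem}\label{th.s}
Theorem \ref{th.main} holds for $G=S_N^+$.
\end{theorem}

The cases $N\le4$ are easy and are dealt with in \S\ref{subse.pf}. Everywhere else in this section $N\ge5$, and we put
\[
r=N-3,\qquad \Omega_l=\{1,\dots,N\}\setminus\{l\},\qquad N_l=|\Omega_l|\qquad(0\le l\le N).
\]
The indices $i,j,k$ range over $\Omega_0$. Let $Z_l$ be the space of scalar circulations on $\Omega_l$. Cochains on $\Omega_l$ are extended by zero to $\Omega_0$ when necessary.

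Let $K=K_0\oplus\cdots\oplus K_N$ be a Hilbert $B$-module with coordinate projections $E_l$. We write $x=(x^l)$ for its elements and call $l$ the {\it type} of $x^l$. Set
\[
K_{ij}=(1-E_i-E_j)K\quad(i\ne j),\qquad Z=\bigoplus_{l=0}^N Z_l\otimes K_l,
\]
and let $\iota_{ij}:K\to Z$ be the adjoint of the evaluation map $\zeta\mapsto\zeta_{ij}=(\zeta^l_{ij})_l$. Then $\iota_{ij}=-\iota_{ji}$ vanishes on $K_i$ and $K_j$, and $\sum_j\iota_{ij}=0$.

\begin{definition}\label{def.datum}
A {\it datum} on $K$ consists of operators $M$, $A_{ij}$, $T$, $\Gamma$ as follows.
\begin{enumerate}[(a)]
\item $M$ is positive and invertible on $K$, and $A_{ii}=ME_i(E_iME_i)^{-1}E_iM$, the inverse being taken on $K_i$.
\item For $i\ne j$, $A_{ij}=A_{ji}$ is a positive invertible operator on $K_{ij}$, extended by zero to $K$. Moreover $\sum_{j}A_{ij}=M$ for every $i$.
\item $T:Z\to B$ is an operator, $\Gamma$ is positive and invertible on $Z$, and
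\begin{equation}\label{eq.datum}
\iota_{ij}^*(T^*T+\Gamma)\iota_{ik}=\delta_{jk}A_{ij}-A_{ij}M^{-1}A_{ik}\qquad(j,k\ne i).
\end{equation}
\end{enumerate}
\end{definition}

Conditions (a) and (b) give $A_{ii}M^{-1}A_{ij}=\delta_{ij}A_{ii}$. So \eqref{eq.datum} is automatic when $j=i$ or $k=i$, and its right hand side sums to zero over $j$ and over $k$. The operator $M-A_{ii}$ is a Schur complement: it vanishes on $K_i$, and its inverse on $(1-E_i)K$ is the compression of $M^{-1}$.

\begin{example}\label{ex.flat}
Take $K_0=B^2$ and $K_l=0$ for $l\ge1$. By \eqref{eq.hodge}, $\iota_{ij}^*\iota_{ik}=\delta_{jk}-(1+\delta_{jk})/N$ for $j,k\neq i$. Therefore
\[
M=1,\qquad A_{ij}=\frac1{N-1}\quad(i\ne j),\qquad T=0,\qquad \Gamma=\frac N{(N-1)^2}
\]
is a datum $\cD^\flat$. It can be added as a direct summand to any other datum, whose $T$ is then extended by zero.
\end{example}

\subsection{From data to magic unitaries}

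Given a datum, put $L=B\oplus Z$ and define
\[
S=(T,\Gamma^{1/2}):Z\to L,\qquad V_{ij}=(M^{-1/2}A_{ij},\,S\iota_{ij}):K\to K\oplus L.
\]
Then
\begin{equation}\label{eq.v}
V_{ij}^*V_{ik}=\delta_{jk}A_{ij},\qquad \sum_jV_{ij}=(M^{1/2},0).
\end{equation}
The range of $V_{ij}$ has a projection $P_{ij}$. It equals $V_{ij}A_{ij}^{-1}V_{ij}^*$ for $i\ne j$, with the inverse taken on $K_{ij}$, and $M^{-1/2}A_{ii}M^{-1/2}\oplus0$ for $i=j$.

\begin{proposition}\label{pr.close}
Let $L'=L\oplus B^m$ and let $\widetilde W_{ij}=\widetilde W_{ji}\in L'$, $i\neq j$, be vectors with $\ip{\widetilde W_{ij}}{\widetilde W_{ij}}$ invertible. Assume that $\widetilde W_{ij}$ is orthogonal to the range of every $S\iota_{ik}$, and to $\widetilde W_{ik}$ for $k\ne i,j$.

Then there is a magic unitary $(Q_{ij})$ on $K\oplus L'$ such that $Q_{ij}$ is the projection onto $V_{ij}K\oplus\widetilde W_{ij}B$ for $i\ne j$. It satisfies $Q_{ij}(M^{1/2}x,0)=V_{ij}x$ for all $i,j$ and $x\in K$.
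\end{proposition}
\begin{proof}
Let $\Upsilon$ be the symmetry equal to $-1$ on $K$ and to $1$ on $L'$. Since $\Upsilon V_{ij}=-V_{ji}$, it conjugates $Q_{ij}$ to $Q_{ji}$ and commutes with $P_{ii}$. By \eqref{eq.v}, the projections $P_{ii}$ and $Q_{ij}$, $j\ne i$, are mutually orthogonal, and the range of their sum contains $K$. That sum therefore commutes with $\Upsilon$. Hence
\[
\sum_{j\ne i}Q_{ij}=\sum_{j\ne i}Q_{ji},
\]
and we let $Q_{ii}$ be the complementary projection. As $Q_{ii}\ge P_{ii}$, the last assertion follows from \eqref{eq.v}.
\end{proof}

\subsection{Perturbing data}

We next show that approximate data can be corrected. Let $f_1,\dots,f_N\in B$ be projections and take $K_0=B$, $K_l=f_lB$. The same projections define a module over $B_\infty=\ell^\infty(B)/c_0(B)$.

\begin{proposition}\label{pr.pert}
If $\cD$ is a datum on this module over $B_\infty$, then $\cD\oplus\cD^\flat$ is represented by a sequence whose terms, from some point on, are data over $B$.
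\end{proposition}

This rests on a piece of linear algebra. Fix two types $l,l'$. Call a family of scalars
\[
c^i_{jk},\qquad i\in\Omega_l\cap\Omega_{l'},\quad j\in\Omega_l\setminus\{i\},\quad k\in\Omega_{l'}\setminus\{i\}
\]
{\it compatible} if it sums to zero over $j$ and over $k$, and $c^i_{jj}=c^j_{ii}$ whenever this makes sense. The {\it products} $c^i_{jk}=\zeta_{ij}\zeta'_{ik}$, with $\zeta\in Z_l$ and $\zeta'\in Z_{l'}$, are compatible.

\begin{lemma}\label{le.span}
The products span the compatible families, except when $N=5$ and $l=l'\ne0$. In that case they span the kernel of
\[
\kappa(c)=\sum\sgn(i,j,k,m)\,c^i_{jk},
\]
where $(i,j,k,m)$ runs over the orderings of $\Omega_l$.
\end{lemma}
\begin{proof}
Put $\Omega=\Omega_l\cap\Omega_{l'}$.

{\bf Case 1: $l\ne l'$.} By symmetry assume $l'\ne0$, so that $\Omega_l=\Omega\cup\{l'\}$. We need a $Z_{l'}$-valued circulation $y$ on $\Omega_l$ with $(y_{ij})_{ik}=c^i_{jk}$. For $i<j$ in $\Omega$, prescribe $(y_{ij})_{ik}=c^i_{jk}$ and $(y_{ij})_{jk}=-c^j_{ik}$. By compatibility these values agree on the edge $ij$ and have divergence zero at $i$ and $j$. The other divergences add up to zero, so they can be cancelled using the edges within $\Omega_{l'}\setminus\{i,j\}$. This defines $y_{ij}=-y_{ji}\in Z_{l'}$. Finish by setting $y_{il'}=-\sum_{j\in\Omega}y_{ij}$.

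{\bf Case 2: $l=l'$ and $|\Omega|\ge5$.} The diagonal $\{i,j\}\mapsto c^i_{jj}$ of the product of a triangle with itself is the indicator function of its three edges. Such indicators span all functions on edges. Indeed, a function summing to zero on every triangle takes equal values on disjoint edges, so it is constant, and hence zero. We may thus assume that all $c^i_{jj}$ vanish.

The product of two triangles meeting only at $i$ is zero at all other vertices. At $i$ it is the matrix $(e_j-e_{j'})\otimes(e_k-e_{k'})$, where $j,j',k,k'$ are distinct. Suppose that $(y_{jk})_{j\ne k}$ annihilates all these matrices. Then $y_{jk}-y_{j'k}$ does not depend on $k\notin\{j,j'\}$. Any three indices in $\Omega\setminus\{i\}$ leave a fourth available as $k$, so these differences have the form $\mu_j-\mu_{j'}$. Thus $y_{jk}=\mu_j+\nu_k$, and $y$ annihilates $c^i$.

{\bf Case 3: $l=l'$ and $|\Omega|=4$.} A $3\times3$ matrix with zero diagonal and zero row and column sums is unique up to scaling, and is antisymmetric. So the compatible families have dimension at most $6+4$, and $\kappa$ is nonzero on them. Any two triangles share an edge. Transposing its ends reverses both triangles and the sign of $\kappa$, so $\kappa$ vanishes on products. Finally, the $9$-dimensional space $Z_l\otimes Z_l$ maps injectively: if $y$ is in the kernel, then each $y_{ij}$ is a circulation supported on the single edge opposite to $ij$, and so is zero.
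\end{proof}

\begin{proof}[Proof of Proposition \ref{pr.pert}]
Choose bounded sequences representing $M$, $T$, $\Gamma$ and $A_{ij}=A_{ji}$ for $i\ne j$, with the required supports, and positive and uniformly invertible where Definition \ref{def.datum} asks for invertibility. Define $A_{ii}$ by (a). We suppress the index of the sequence. All corrections below are self-adjoint and tend to zero, so they eventually preserve positivity and invertibility.

The errors $M-\sum_jA_{ij}$ tend to zero, and their $(l,l')$ blocks vanish unless $i\in\Omega_l\cap\Omega_{l'}$. This set has two further elements $j,k$. Add half of the block to $A_{ij}$ and to $A_{ik}$, and subtract half of it from $A_{jk}$. Doing so for all $i,l,l'$ and taking real parts, we obtain (b).

Now add $\cD^\flat$, and let $X^i_{jk}$ be the right hand side of \eqref{eq.datum} minus the left. These operators tend to zero, they satisfy $(X^i_{jk})^*=X^i_{kj}$, and each block $E_lXE_{l'}$ is an operator-valued compatible family. If $N\ge6$, Lemma \ref{le.span} provides fixed scalar linear maps which, applied block by block, give an operator $\Gamma'\to0$ on $Z$ with $\iota_{ij}^*\Gamma'\iota_{ik}=X^i_{jk}$. Adding the real part of $\Gamma'$ to $\Gamma$ gives (c).

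For $N=5$ the same argument applies once the skew-adjoint operators $\kappa_l=\kappa(E_lXE_l)$, $l\ge1$, have been made zero. Label the three perfect matchings of $\Omega_l$ by the three cube roots of unity, and let $\theta_{ij}=\theta_{ji}$ be the label of the matching containing $ij$. The number
\[
\gamma=\kappa(\ol{\theta_{ij}}\theta_{ik})=\pm12\sqrt{-3}
\]
is nonzero and imaginary. Write $\kappa_l/\gamma=Y_+^2-Y_-^2$, with $Y_\pm\to0$ positive operators on $K_l$. For distinct $i,j\in\Omega_l$ consider the map
\[
C^l_{ij}=(\theta_{ij}Y_+,\ \ol{\theta_{ij}}Y_-):K_l\to B^2
\]
into the module of $\cD^\flat$, and add $C^l_{ij}+(C^l_{ij})^*$ to $A_{ij}$. Do this for each $l$. Since $\sum_j\theta_{ij}=0$, condition (b) is preserved. Since $M$ and the old $A_{ij}$ respect the splitting off of $\cD^\flat$, the block $E_lX^i_{jk}E_l$ decreases by exactly $(C^l_{ij})^*C^l_{ik}$. Thus $\kappa_l$ decreases by $\gamma(Y_+^2-Y_-^2)$ and becomes zero.
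\end{proof}

\subsection{A path of data}

Let $(p_{ij})$ be a magic unitary over $B$, and put
\[
f_l=p_{ll},\qquad a_{ij}=\tfrac12(p_{ij}+p_{ji}),\qquad b_{ij}=\tfrac12(p_{ij}-p_{ji}),\qquad K_0=B,\qquad K_l=f_lB.
\]
For $i\ne j$, both $a_{ij}$ and $b_{ij}$ annihilate $f_i$ and $f_j$. We describe self-adjoint operators by their quadratic forms $M[x]=\ip x{Mx}$ in a faithful representation of $B$ on a Hilbert space $H$. There $K_0$ becomes $H$ and $K_l$ becomes $f_lH$.

Fix $0\le t<1$ and let $s=\sqrt t$. For $x\in K$ put
\[
h(x)=x^0+s\sum_{l\ge1}x^l,\qquad w(x)=\frac{x^0}{N-2}+\frac s{N-3}\sum_{l\ge1}x^l,
\]
\[
R[x]=\frac{\|x^0\|^2}{(N-1)(N-2)^2}+\frac{r-t}{r(N-2)}\sum_{l\ge1}\|x^l\|^2.
\]
The first three components of our datum are
\begin{align}
M[x]&=\|h(x)\|^2+(1-t)\sum_{l\ge1}\|x^l\|^2,\label{eq.m}\\
A_{ij}[x]&=t\ip{h(x)}{a_{ij}h(x)}+(1-t)\big(r\|w(x)\|^2+R[x]\big)\qquad(i\ne j,\ x\in K_{ij}),\label{eq.a}\\
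T\zeta&=t\sum_{i<j}b_{ij}h(\zeta_{ij}).\label{eq.t}
\end{align}

To define $\Gamma$ we need some quadratic forms with scalar coefficients on $\bigoplus_lZ_l\otimes H$. For $\zeta=(\zeta^l)$, define a $2$-cochain on $\Omega_l$ by
\[
\phi^l=\frac{d\zeta^l}{(N_l-1)(N_l-2)},
\]
and extend it by zero on the triangles containing $l$. On $\Omega_0$, set
\[
\phi=\sum_{l\ge0}\phi^l,\qquad\omega=d^*\phi,\qquad\xi=\sum_{l\ge0}(N_l-2)\,d^*\phi^l,
\]
and
\[
\Sigma(\zeta)=\sum_{l\ge1}\|\phi^l\|^2,\qquad\Xi(\zeta)=\|\omega\|^2-\|\phi\|^2,\qquad\Lambda=(r-1)(\Xi+r\Sigma)+\|\phi^0\|^2.
\]
For $j\ne k$, regard $\alpha=\phi_{j\,\cdot\,\cdot}$ and $\beta=\phi_{k\,\cdot\,\cdot}$ as $1$-cochains on $I=\Omega_0\setminus\{j,k\}$. With $d^*$ computed on $I$, put
\[
\Theta_{jk}(\zeta)=\|\xi_{jk}\|^2+\|\omega_{jk}\|^2+2\re\big(\ip{d^*\alpha}{d^*\beta}-\ip\alpha\beta\big).
\]
Finally, write $\zeta'=(\zeta^0,s\zeta^1,\dots,s\zeta^N)$ and define
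\begin{equation}\label{eq.g}
\Gamma[\zeta]=(1-t)\Big(t\sum_{j<k}\Theta_{jk}(a_{jk}^{1/2}\zeta')+(r-t)\big(\Xi(\zeta')+r\Sigma(\zeta)\big)+\|\phi^0\|^2\Big).
\end{equation}
The matrix entries of all these operators are polynomials in $s$ and the $p_{ij}$. At $t=0$ they involve only the $f_l$.

\begin{proposition}\label{pr.path}
For $0\le t<1$, formulas \eqref{eq.m}--\eqref{eq.g} define a datum $\cD_t$. It satisfies $T\iota_{ij}=t\,b_{ij}h$ and $\Gamma\ge c(1-t)$, where $c>0$ depends only on $N$. For $t=0$ the formulas define a datum for arbitrary projections $f_l$.
\end{proposition}

The positivity of $\Gamma$ comes from the following inequalities, proved in \S\ref{subse.ineq}.

\begin{lemma}\label{le.ineq}
We have $\Xi+\Sigma\ge0$, and hence $\Lambda\ge\Sigma+\|\phi^0\|^2$. If $\zeta^j=\zeta^k=0$, then
\[
\Theta_{jk}(\zeta)\ge-\frac{20}{11N}\Lambda(\zeta).
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{pr.path}]
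{\bf Step 1: row sums.} The operators $M$ and $A_{ij}$ are visibly positive and invertible on their modules. As $E_iME_i=E_i$,
\begin{equation}\label{eq.aii}
A_{ii}[x]=\|sf_ih(x)+(1-t)x^i\|^2.
\end{equation}
For distinct $l,l'\ge1$, the coefficients of the form $r\|w\|^2+R$ at the pairs of types $(0,0)$, $(0,l)$, $(l,l')$ and $(l,l)$ are
\[
\frac1{N-1},\qquad\frac s{N-2},\qquad\frac t{N-3},\qquad\frac{1+t}{N-2}.
\]
For types other than $i$, each denominator counts the $j\ne i$ such that both types occur in $K_{ij}$. Since also $\sum_{j\ne i}a_{ij}=1-f_i$, for $x^i=0$ we get
\begin{equation}\label{eq.schur}
\sum_{j\ne i}A_{ij}[x]=\ip{h(x)}{(1-tf_i)h(x)}+(1-t)\sum_{l\ge1}\|x^l\|^2=M[x]-A_{ii}[x].
\end{equation}
Both outer operators vanish on $K_i$, so (b) holds.

{\bf Step 2: the right hand side of \eqref{eq.datum}.} Fix $i$. We compare the two sides as quadratic forms on tuples $(x_j)_{j\ne i}$ with $x_j\in K_{ij}$. The tuples $x_j=(1-E_i-E_j)x$ lie in the kernel of both, so we may assume that $\sum_jx_j=0$. Put
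\[
h_j=h(x_j),\qquad w_j=w(x_j),\qquad\mu=\sum_{j}a_{ij}h_j,
\]
where sums over $j$ now omit $i$. For $y\in(1-E_i)K$, the projection of $y$ onto $K_{ij}$ is sent by $w$ to $w(y)-sy^j/r$. Using $\sum_jx_j=0$, we obtain
\[
\sum_j\ip{A_{ij}x_j}y=t\ip\mu{h(y)}-(1-t)s\sum_j\ip{f_jw_j}{y^j}.
\]
The Schur complement \eqref{eq.schur} is block diagonal in the coordinates $h(y)$ and $y^j$, and $f_i\mu=0$. Hence
\[
M^{-1}\Big[\sum_jA_{ij}x_j\Big]=t^2\|\mu\|^2+t(1-t)\sum_j\|f_jw_j\|^2.
\]
The parallelogram law for $\sum_jp_{ij}h_j$ and $\sum_jp_{ji}h_j$ reads
\[
\|\mu\|^2+\Big\|\sum_jb_{ij}h_j\Big\|^2=\sum_j\ip{h_j}{a_{ij}h_j}.
\]
The right hand side of \eqref{eq.datum} is therefore the form
\begin{equation}\label{eq.target}
t^2\Big\|\sum_jb_{ij}h_j\Big\|^2+(1-t)\sum_j\Big(t\ip{h_j}{a_{ij}h_j}+t\ip{w_j}{(1-f_j)w_j}+(r-t)\|w_j\|^2+R[x_j]\Big).
\end{equation}

{\bf Step 3: the left hand side.} We must evaluate $T^*T+\Gamma$ at $\zeta=\sum_j\iota_{ij}x_j$. In each type $l$, this differs by a gradient on $\Omega_l$ from the cochain with values $x_j^l$ on the edges $ij$ and zero elsewhere. The expression \eqref{eq.t} vanishes on such gradients, because $\sum_{k\in\Omega_l}b_{jk}$ annihilates $K_l$ for $j\in\Omega_l$. So $T\iota_{ij}=t\,b_{ij}h$, and $\|T\zeta\|^2$ is the first term of \eqref{eq.target}.

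Next, $\phi^l$ vanishes on triangles not containing $i$, and
\[
\phi^l_{ijk}=\frac{x_j^l-x_k^l}{(N_l-1)(N_l-2)}\qquad(i,j,k\in\Omega_l\text{ distinct}).
\]
Since $\sum_jx_j=0$, this gives
\begin{equation}\label{eq.r}
(r-t)r\Sigma(\zeta)+\|\phi^0\|^2=\sum_jR[x_j].
\end{equation}
It also shows that the cochains attached to $\zeta'$ satisfy
\[
\omega_{ij}=w_j,\qquad\xi_{ij}=h_j,\qquad\omega_{jk}=\phi_{ijk}\qquad(j,k\ne i).
\]
In particular $\Xi(\zeta')=\sum_j\|w_j\|^2$.

It remains to compute the $\Theta$ terms. For an edge $ik$ we have $\beta=0$, so
\[
\Theta_{ik}(a_{ik}^{1/2}\zeta')=\ip{h_k}{a_{ik}h_k}+\ip{w_k}{a_{ik}w_k}.
\]
Now let $j,k\ne i$. Multiply all vectors by $a_{jk}^{1/2}$, without recording this in the notation. This kills the types $j$ and $k$. With $g=\phi_{ijk}$ we then have
\[
\omega_{jk}=g,\qquad\xi_{jk}=w_j-w_k-g,\qquad(d^*\alpha)_i=w_j-g,\qquad(d^*\beta)_i=w_k+g.
\]
The cochains $\alpha$ and $\beta$ are supported on edges containing $i$, so the other vertices contribute exactly $\ip\alpha\beta$ to $\ip{d^*\alpha}{d^*\beta}$. Thus the value of $\Theta_{jk}$ is
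\[
\|w_j-w_k-g\|^2+\|g\|^2+2\re\ip{w_j-g}{w_k+g}=\|w_j\|^2+\|w_k\|^2.
\]
Restoring the factors $a_{jk}^{1/2}$ and summing over all edges,
\[
\sum_{j<k}\Theta_{jk}(a_{jk}^{1/2}\zeta')=\sum_{j\ne i}\big(\ip{h_j}{a_{ij}h_j}+\ip{w_j}{(1-f_j)w_j}\big).
\]
Together with \eqref{eq.r} and the value of $\Xi(\zeta')$, this identifies $\Gamma[\zeta]$ with the second term of \eqref{eq.target}.

{\bf Step 4: positivity.} Let $\zeta\in Z$ be arbitrary. The form $\Lambda$ is positive with scalar coefficients, and $\sum_{j<k}a_{jk}\le N/2$. So Lemma \ref{le.ineq} gives
\[
\sum_{j<k}\Theta_{jk}(a_{jk}^{1/2}\zeta')\ge-\tfrac{10}{11}\Lambda(\zeta').
\]
Since $\Sigma(\zeta')=t\Sigma(\zeta)$ and $r-t\ge r-1\ge1$, it follows that
\[
\frac{\Gamma[\zeta]}{1-t}\ge\tfrac1{11}\Lambda(\zeta')+(1-t)\Sigma(\zeta)\ge\tfrac1{11}\big(\Sigma(\zeta)+\|\phi^0\|^2\big).
\]
By \eqref{eq.hodge}, $\|d\zeta^l\|^2=N_l\|\zeta^l\|^2$, so the last expression is at least $c\|\zeta\|^2$.

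When $t=0$, every term involving $a_{ij}$ or $b_{ij}$ drops out of the four steps, and no relation among the $f_l$ is used.
\end{proof}

\subsection{Lifting magic unitaries}\label{subse.pf}

\begin{proof}[Proof of Theorem \ref{th.s}]
Suppose first that $N\le4$. Then $C(S_N^+)$ is finite-dimensional or, for $N=4$, embeds into $C(SU_2,M_4)$ by \cite{bc}. So it is nuclear and RFD. By nuclearity its identity map is approximated by composites of ucp maps $C(S_N^+)\to M_m\to C(S^+_N)$. States on $M_m(C(S_N^+))$ are weak$^*$ limits of vector states of finite-dimensional representations, so the first map can be approximated by compressions of finite-dimensional representations. The second has the form $y\mapsto\ip v{(y\otimes1_m)v}$ for a column $v$ over $C(S^+_N)$. Lift $\pi(v)$ to $B$ and apply Lemma \ref{le.norm}(1).

From now on $N\ge5$.

{\bf Step 1: reduction to a universal case.} Let $\cF$ be the universal $C^*$-algebra generated by $N^2$ projections $\tilde p_{ij}$. Let $q_0:\cF\to C(S_N^+)$ send them to the generators, which we denote by $p_{ij}$. It is enough to find $(n,\eps)$-lifts $\rho$ of the identity along $q_0$, with $n$ independent of $\eps$. Indeed, given $q$ and $\pi$, lift $\pi(p_{ij})$ to a positive contraction $y_{ij}\in B$ and consider the morphism
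\[
\cF\to M_2(B),\qquad\tilde p_{ij}\mapsto\begin{pmatrix}y_{ij}&(y_{ij}-y_{ij}^2)^{1/2}\\(y_{ij}-y_{ij}^2)^{1/2}&1-y_{ij}\end{pmatrix}.
\]
After applying $q$ it becomes diagonal, with first entry $\pi q_0$. Composing it with $\rho$ gives a $(2n,\eps)$-lift of $\pi$.

{\bf Step 2: lifting $\cD_t$.} Fix $0<t<1$. Let $(e_\nu)$ be a quasicentral approximate unit of $\ker q_0$, and let $\tau\in\cF_\infty$ be the class of $(t(1-e_\nu))_\nu$. It commutes with $\cF$ and annihilates $\ker q_0$.

Substitute $\tau$ for $t$ and $\tilde p_{ij}$ for $p_{ij}$ in \eqref{eq.m}--\eqref{eq.g}. In an irreducible representation of $C^*(\cF,\tau)$, the element $\tau$ is a scalar in $[0,t]$. Either this scalar is zero, or $(\tilde p_{ij})$ becomes a magic unitary. In both cases Proposition \ref{pr.path} applies. Equalities, positivity and invertibility can all be tested in irreducible representations, so we have a datum over $\cF_\infty$.

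Proposition \ref{pr.pert} now yields data over $\cF$ whose images under $q_0$ converge to $\cD_t\oplus\cD^\flat$.

{\bf Step 3: the lift.} Put $\eta=1-t$. Take one of these data, and let $e_0=1\in K_0$ be the generator that does not come from $\cD^\flat$. In $K\oplus L=K\oplus\cF\oplus Z$, set
\[
v_-=(M^{1/2}e_0,0,0),\qquad v_+=(0,1,0),\qquad v=(v_-+v_+)/\sqrt2.
\]
For $i\ne j$ let $Z^{ij}\subset Z$ be the sum of the ranges of all $\iota_{ik}$ and $\iota_{jk}$. In each type $l$ it is a fixed subspace of $Z_l$ tensored with $K_l$. As $S^*S$ is invertible, there is a projection $\Pi_{ij}$ of $L$ onto $SZ^{ij}$. Define
\[
W_{ij}=W_{ji}=(1-\Pi_{ij})v_+\cdot\tfrac12(\tilde p_{ij}+\tilde p_{ji}).
\]
For each ordered pair $(e,e')$ of distinct edges with a common vertex, add one copy of $\cF$ to $L$. In that copy give $W_e$ the coordinate $\eta^{1/4}$, give $W_{e'}$ the coordinate $-\frac12\eta^{-1/4}\ip{W_e}{W_{e'}}$, and give the other vectors the coordinate $0$.

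The resulting vectors $\widetilde W_{ij}$ satisfy the hypotheses of Proposition \ref{pr.close}. We obtain a magic unitary $(Q_{ij})$ on a summand of a free $\cF$-module whose rank depends only on $N$. By Lemma \ref{le.norm}(1), it suffices to show that, for data far enough along the sequence,
\begin{equation}\label{eq.goal}
q_0\ip v{Q_{ij}v}=p_{ij}+O(\eta^{1/4}).
\end{equation}
Summing over $j$ then controls $q_0\ip vv$, and $\eta$ is arbitrarily small.

{\bf Step 4: proof of \eqref{eq.goal}.} The construction in Step 3 commutes with $q_0$ and is continuous in the datum. The summand $\cD^\flat$ splits off and does not meet $v$. So we may compute with $\cD_t$ itself, over $C(S_N^+)$.

There $v_\pm$ are orthonormal. By \eqref{eq.m}, \eqref{eq.a} and \eqref{eq.aii},
\[
M^{-1}=O(\eta^{-1}),\qquad M^{-1}h^*=e_0,\qquad A_{ij}=h^*a_{ij}h+O(\eta)
\]
for all $i,j$. Consequently
\begin{equation}\label{eq.est}
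A_{ij}M^{-1}=O(1),\qquad V_{ij}^*v_-=h^*a_{ij}+O(\eta),\qquad V_{ij}^*v_+=t\,h^*b_{ij}.
\end{equation}
Consider the vectors
\[
U_{ij}=v_-b_{ij}+v_+a_{ij},\qquad\text{for which}\quad\sum_jU_{ij}=v_+.
\]
For $k\ne j$ the magic relations give $a_{ik}b_{ij}+b_{ik}a_{ij}=0$ and $a_{ik}a_{ij}+b_{ik}b_{ij}=0$. Hence $V_{ik}^*U_{ij}=O(\eta)$ and $\ip{U_{ik}}{U_{ij}}=0$. We claim that
\begin{equation}\label{eq.claim}
U_{ij}=P_{ij}U_{ij}+W_{ij}+O(\eta^{1/2})\qquad(i\ne j).
\end{equation}

Write $(1-P_{ij})U_{ij}=(y,y')\in K\oplus L$. Then $V_{ik}^*(y,y')=O(\eta)$ for every $k$. Summing over $k$ gives $M^{1/2}y=O(\eta)$. Therefore $y=O(\eta^{1/2})$ and, by \eqref{eq.est}, $A_{ik}M^{-1/2}y=O(\eta)$. It follows that $\iota_{ik}^*S^*y'=O(\eta)$ for every $k$.

Applying the symmetry $\Upsilon$ shows that $(1-P_{ji})U_{ji}=(-y,y')$, so also $\iota_{jk}^*S^*y'=O(\eta)$. Thus the projection of $S^*y'$ onto $Z^{ij}$ is $O(\eta)$. Since $S^*S\ge c\eta$, we get $\Pi_{ij}y'=O(\eta^{1/2})$. The $L$-component of $P_{ij}U_{ij}$ lies in $SZ^{ij}$, so $(1-\Pi_{ij})y'=W_{ij}$. This proves \eqref{eq.claim}.

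For distinct $i,j,k$, insert \eqref{eq.claim} into $\ip{U_{ij}}{U_{ik}}=0$. The terms containing $P_{ij}$ or $P_{ik}$ vanish, leaving $\ip{W_{ij}}{W_{ik}}=O(\eta^{1/2})$. Hence $\widetilde W_{ij}=W_{ij}+O(\eta^{1/4})$, and $U_{ij}$ is within $O(\eta^{1/4})$ of the range of $Q_{ij}$ for $i\neq j$.

The same is true of $U_{ii}=v_+f_i$. Indeed, let $k\ne i$. Then $P_{ik}U_{ii}=0$ by \eqref{eq.est}, and so $\ip{\widetilde W_{ik}}{U_{ii}}=O(\eta^{1/2})$ by \eqref{eq.claim}. As $\ip{\widetilde W_{ik}}{\widetilde W_{ik}}\ge\eta^{1/2}$, this gives $Q_{ik}U_{ii}=O(\eta^{1/4})$.

We conclude that $Q_{ij}v_+=U_{ij}+O(\eta^{1/4})$ for all $i,j$. By Proposition \ref{pr.close}, also $\ip{v_-}{Q_{ij}v_-}=\ip{e_0}{A_{ij}e_0}=a_{ij}+O(\eta)$. Therefore
\[
\ip v{Q_{ij}v}=\tfrac12(a_{ij}+2b_{ij}+a_{ij})+O(\eta^{1/4})=p_{ij}+O(\eta^{1/4}).\qedhere
\]
\end{proof}

\subsection{An inequality for cochains}\label{subse.ineq}

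\begin{proof}[Proof of Lemma \ref{le.ineq}]
The cochain $\phi^l$ is closed on $\Omega_l$ and zero on triangles containing $l$. So for every four-element set $F\subset\Omega_0$,
\begin{equation}\label{eq.dphi}
(d\phi)_F=\sum_{l\in F}\pm\phi^l_{F\setminus\{l\}}.
\end{equation}
Each summand of $\Sigma$ corresponds to exactly one pair $(F,l)$, whence $\|d\phi\|^2\le4\Sigma$. By \eqref{eq.hodge},
\begin{equation}\label{eq.h2}
\|\omega\|^2+\|d\phi\|^2=N\|\phi\|^2.
\end{equation}
It follows that $\|\phi\|^2\le\|\omega\|^2+\Sigma$, which is the first assertion.

For the second, take the edge to be $\{1,2\}$. Thus $\zeta^1=\zeta^2=0$ and $I=\{3,\dots,N\}$. Subscripts $\mathrm g$ and $\mathrm c$ denote the gradient and circulation parts of a $1$-cochain on $I$. By \eqref{eq.hodge} on $I$,
\begin{equation}\label{eq.theta}
\Theta_{12}\ge2r\re\ip{\alpha_{\mathrm g}}{\beta_{\mathrm g}}-2\re\ip{\alpha_{\mathrm c}}{\beta_{\mathrm c}}.
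\end{equation}

{\bf The case $N\ge6$.} If $F\not\subset I$, then \eqref{eq.dphi} has at most three nonzero terms. These sets contribute at most $3\Sigma\le r\Sigma$ to $\|d\phi\|^2$. The sets $F\subset I$ contribute at most $(N-2)\|\phi|_I\|^2$. So \eqref{eq.h2} gives
\[
\Xi+r\Sigma=(N-1)\|\phi\|^2-\|d\phi\|^2+r\Sigma\ge(N-1)\big(\|\alpha\|^2+\|\beta\|^2\big).
\]
By \eqref{eq.theta},
\[
\Theta_{12}\ge-r\big(\|\alpha\|^2+\|\beta\|^2\big)\ge-\frac{N-3}{(N-4)(N-1)}\Lambda.
\]
The fraction is at most $20/(11N)$, because $9N^2-67N+80\ge0$ for $N\ge6$.

{\bf The case $N=5$.} Now
\[
\Lambda=4\|\phi\|^2+\|\phi^0\|^2+2\Sigma-\|d\phi\|^2.
\]
Put $\lambda=(\alpha-\beta)_{\mathrm g}$. By \eqref{eq.theta}, $\Theta_{12}\ge-\|\lambda\|^2-\|\alpha_{\mathrm c}\|^2-\|\beta_{\mathrm c}\|^2$. It therefore suffices to prove that
\begin{equation}\label{eq.five}
\Lambda\ge\tfrac{11}4\big(\|\lambda\|^2+\|\alpha_{\mathrm c}\|^2+\|\beta_{\mathrm c}\|^2\big).
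\end{equation}

Let $g_j=\phi_{12j}$ for $j\in I$. Superscripts denote the components of each type, and $\alpha'=\alpha-\alpha^0$, $\beta'=\beta-\beta^0$. For $\{j,k,l\}=I$ put $\sigma_l=g^j_k+g^k_j$. Then
\[
\Sigma=\sum_{j\ne k}\|g^j_k\|^2+\|\alpha'\|^2+\|\beta'\|^2,\qquad
\|d\phi\|^2=\sum_{j<k}\|g^j_k-g^k_j\|^2+3\|\alpha'_{\mathrm c}\|^2+3\|\beta'_{\mathrm c}\|^2,
\]
the second equality by \eqref{eq.dphi}. Hence
\[
2\Sigma-\|d\phi\|^2\ge\|\sigma\|^2-\|\alpha'_{\mathrm c}\|^2-\|\beta'_{\mathrm c}\|^2.
\]
On the triangle $I$ we have $\phi=\phi^0=d\alpha^0=d\beta^0$. This triangle contributes $\frac{15}2(\|\alpha^0_{\mathrm c}\|^2+\|\beta^0_{\mathrm c}\|^2)$ to $4\|\phi\|^2+\|\phi^0\|^2$. Moreover $\|\alpha'_{\mathrm c}\|^2\le\frac54\|\alpha_{\mathrm c}\|^2+5\|\alpha^0_{\mathrm c}\|^2$, and likewise for $\beta$. With $\lambda^0=\alpha^0-\beta^0=dg^0$, we arrive at
\begin{equation}\label{eq.last}
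\Lambda\ge\tfrac{11}4\big(\|\alpha_{\mathrm c}\|^2+\|\beta_{\mathrm c}\|^2\big)+2\|\lambda\|^2+\tfrac12\|\lambda^0\|^2+4\|g\|^2+\|\sigma\|^2.
\end{equation}

Since $\phi^l$ is closed on $\Omega_l$, we have $(\alpha'-\beta')_{jk}=g^l_k-g^l_j$. This gives $g-\sigma=g^0+d^*(\alpha'-\beta')$, and so $d(g-\sigma)=3\lambda-2\lambda^0$. Thus
\[
4\|g\|^2+\|\sigma\|^2\ge\tfrac45\|g-\sigma\|^2\ge\tfrac14\|3\lambda-2\lambda^0\|^2.
\]
By convexity, $\frac12\|\lambda^0\|^2+\frac14\|3\lambda-2\lambda^0\|^2\ge\frac34\|\lambda\|^2$. So \eqref{eq.last} implies \eqref{eq.five}.
\end{proof}

\section{An application to free orthogonal and unitary groups}\label{se.appl}

\begin{theorem}\label{th.o}
Theorem \ref{th.main} holds for $G=O_N^+$.
\end{theorem}
\begin{proof}
Write $u_{ij}$ for $\pi(u_{ij})$. Call a projection on $\bC^N\otimes\bC^N\otimes\cK$, with $\cK$ a Hilbert module, {\it balanced} if its partial traces over the first and over the second factor both equal $1/N$. The unit vector
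\[
J=N^{-1/2}\sum_{i,j}e_i\otimes e_j\otimes u_{ij}\in\bC^N\otimes\bC^N\otimes\ol B
\]
gives a balanced projection $E=JJ^*$.

Let $w_g$, $g\in\bZ_N^2$, be the Weyl (clock and shift) unitaries in $M_N$. They satisfy $\sum_gw_gxw_g^*=N\Tr(x)1$. Hence
\[
p_{gh}=(w_g\otimes w_h\otimes1)E(w_g\otimes w_h\otimes1)^*
\]
is a magic unitary of size $N^2$ over $M_{N^2}(\ol B)$. By Theorem \ref{th.s} it has an $(n,\eps)$-lift $(\tilde p_{gh})$, acting on $\bC^N\otimes\bC^N\otimes B^n$.

Let $\psi=N^{-1/2}\sum_ie_i\otimes e_i$. The vectors $\psi_g=(w_g^*\otimes1)\psi$ form an orthonormal basis, and the associated rank-one projections $\Psi_g$ have partial traces $1/N$. On $(\bC^N)^{\otimes6}\otimes B^n$, define the projection
\[
\widetilde E=\sum_{g,h}\Psi_g^{13}\,\Psi_h^{24}\,\tilde p_{gh},
\]
where superscripts indicate tensor legs and $\tilde p_{gh}$ acts on legs $5$, $6$ and on $B^n$. It is balanced, with $\cK=(\bC^N)^{\otimes4}\otimes B^n$ consisting of all but the first two legs. Put $y=\psi^{35}\otimes\psi^{46}\otimes e_1\in\cK$. The teleportation identity
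\[
x^{1}\otimes\psi^{35}=\frac1N\sum_g\psi_g^{13}\otimes(w_gx)^{5}\qquad(x\in\bC^N),
\]
its analogue for legs $2,4,6$, and Lemma \ref{le.norm}(2) give
\begin{equation}\label{eq.tele}
q(\widetilde E)(1\otimes1\otimes y)=(1\otimes1\otimes y)E+O(\sqrt\eps).
\end{equation}

Let $\cK'$ be the range of $\widetilde E$, and let $c_{ij}:\cK'\to\cK$ be the restriction of $\sqrt N(e_i^*\otimes e_j^*\otimes1)$. Since $\widetilde E$ is balanced, $c=(c_{ij})$ and its transpose are coisometries. The diagonal entries of the projection $1-c^*c$ add up to $N-\sum_{i,j}c_{ij}^*c_{ij}=0$. So $c$ is unitary, and likewise its transpose. The operators
\[
o_{ij}=\begin{pmatrix}0&c_{ij}\\c_{ij}^*&0\end{pmatrix}
\]
therefore define a representation of $C(O_N^+)$ on $\cK\oplus\cK'$.

Choose preimages $\tilde u_{ij}\in B$ of the $u_{ij}$, and set
\[
y'=\widetilde E\Big(N^{-1/2}\sum_{i,j}e_i\otimes e_j\otimes y\tilde u_{ij}\Big)\in\cK'.
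\]
By \eqref{eq.tele} and $EJ=J$, we have $q\ip{y'}{y'}=1+O(\sqrt\eps)$ and $q\ip y{c_{ij}y'}=u_{ij}+O(\sqrt\eps)$. As the $u_{ij}$ are self-adjoint, Lemma \ref{le.norm}(1) applies to $v=(y,y')/\sqrt2$. The size of the resulting lift depends only on $n$ and $N$. If $N\ge3$, then $N^2\ge5$ and $n$ does not depend on $\eps$.
\end{proof}

\begin{theorem}\label{th.u}
Theorem \ref{th.main} holds for $G=U_N^+$.
\end{theorem}
\begin{proof}
The elements
\[
\begin{pmatrix}0&\pi(u_{ij})^*\\\pi(u_{ij})&0\end{pmatrix}\in M_2(\ol B)
\]
satisfy the relations of $O_N^+$. Let $o_{ij}\in M_n(M_2(B))$ be an $(n,\eps)$-lift, and let $z=1_n\otimes\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The matrices $(zo_{ij})$ and $((zo_{ij})^*)=(o_{ij}z)$ are unitary. So $u_{ij}\mapsto zo_{ij}$ is a morphism, and it is a $(2n,\eps)$-lift of $\pi$.
\end{proof}

This completes the proof of Theorem \ref{th.main}.

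\subsection{Residual finite-dimensionality, lifting and stability}

Let $G$ be any of $U_N^+$, $O_N^+$, $S_N^+$ with $N\ge2$. Fix a surjection $q:C^*(F_\infty)\to C(G)$. By Theorem \ref{th.main} and Lemma \ref{le.norm}(2), there are morphisms $\rho_\nu:C(G)\to M_{n_\nu}(C^*(F_\infty))$ with
\begin{equation}\label{eq.conv}
q(\rho_\nu(x)_{11})\to x\qquad(x\in C(G)).
\end{equation}

\begin{corollary}\label{cor.rfd}
$C(G)$ is residually finite-dimensional.
\end{corollary}
\begin{proof}
By \eqref{eq.conv} the $\rho_\nu$ separate points. Their codomains are RFD by Choi's theorem.
\end{proof}

\begin{corollary}\label{cor.lp}
$C(G)$ has the lifting property. In particular,
\[
C(G)\otimes_{\max}B(\ell^2)=C(G)\otimes_{\min}B(\ell^2).
\]
\end{corollary}
\begin{proof}
By \eqref{eq.conv} and Arveson's theorem, $q$ has a ucp section. Given a ucp map $\varphi:C(G)\to\ol B$, lift $\varphi q$ using the LP of $C^*(F_\infty)$ and compose with that section. The tensor identity holds for every $C^*$-algebra with the LP \cite{kir93}.
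\end{proof}

\begin{remark}
By Corollary \ref{cor.lp}, every morphism from $C(G)$ to a tracial ultraproduct of matrix algebras has a ucp lift. So every hyperlinear trace on $C(G)$ is amenable. For the Haar trace, amenability is the factorization property studied in \cite{bw,chi-tg}.
\end{remark}

The LP and RFD together are known to imply stability up to a finite-dimensional dilation of unspecified size \cite{eck,ffw}. Theorem \ref{th.main} bounds that size.

\begin{corollary}\label{cor.stab}
Equip matrices with either the operator norm or the normalized Hilbert--Schmidt norm. For every $\eps>0$ there are $\delta>0$ and $n$ with the following property, for all $m$. If contractions $x_{ij}\in M_m$ satisfy the defining relations of $C(G)$ to within $\delta$, then there is a representation $\rho:C(G)\to M_{nm}$ such that the upper left $m\times m$ corner of $\rho(u_{ij})$ is within $\eps$ of $x_{ij}$.

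For $U_N^+$ and $O_N^+$ with $N\ge3$, and for $S_N^+$ with $N\ge5$, the number $n$ depends only on $N$.
\end{corollary}
\begin{proof}
Take $n$ from Theorem \ref{th.main} for $\eps/2$. Suppose that there are counterexamples in $M_{m_\nu}$ with $\delta\to0$. They define a morphism from $C(G)$ to the quotient of $B=\prod_\nu M_{m_\nu}$ by the ideal of sequences tending to zero in the chosen norm. An $(n,\eps/2)$-lift of it is a sequence of representations in $M_{nm_\nu}$. For large $\nu$ their corners are within $\eps$ of the given matrices, a contradiction.
\end{proof}

\end{document}
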